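\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[vlined,ruled]{algorithm2e}
\usepackage{hyperref}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\val}{\operatorname{val}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Ball-Preserving Rounding for Diversity Maximization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the following general diversification problem: Given a finite metric space, a matroid on its points and a nondecreasing function $f$, select a basis maximizing the sum of $f(d(a,b))$ over all selected pairs. Max-sum diversification, fair max-min diversification and Riesz energy minimization are special cases.

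We show that, for every metric, every matroid and every $f$, one can find in deterministic polynomial time a basis that is at least as good as the optimum once its distances are stretched by an absolute constant. Hence all power means and all quantiles of the pairwise distances can be approximated within one and the same constant. For the minimum distance, the factors previously known in polynomial time grew almost linearly with the number of groups, even for partition matroids. Relevance scores and coverage costs can be added to the objective. Our constant is very large. For a cardinality constraint, we show that the best possible stretch is exactly $2$.

The main tool is a rounding theorem. Any fractional basis in any metric space is a convex combination of bases that preserve the mass of \emph{every ball}, from above and from below, up to floors, ceilings and a constant factor in the radius. The proof combines a laminar family of nearly isolated clusters with a local search on a spectral potential.
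\end{abstract}

\section{Introduction}

A small selection from a large collection is only useful if its items do not repeat each other. This applies to search results, to training data and to the sites of facilities. Usually the selection must also obey quotas, for instance on the number of items from each source. Diversity maximization models such tasks by a metric space $(X,d)$ on $n$ points and a matroid $M$ on $X$ of rank $k\geq 2$, given by an independence oracle. One looks for a basis whose points are far from each other.

There is no agreement on how to aggregate the $\binom{k}{2}$ distances of a basis~\cite{CH01}, and the different choices have led to different algorithms. In this paper we leave the choice open. For a nondecreasing function $f$, the \emph{$f$-dispersion} of $A\subseteq X$ is
\[
\sum_{\{a,b\}\subseteq A} f(d(a,b))\enspace.
\]
The function $f(t)=t$ gives \emph{max-sum diversification}, $f(t)=\log t$ gives the product of the distances, and $f(t)=-t^{-s}$ gives the negative of the Riesz energy. Threshold functions count the pairs that are far apart, and thereby capture \emph{max-min diversification}. They also capture the independent set problem, so the natural guarantee is one on the distances. We say that a basis $A$ has \emph{stretch} $\lambda$ if
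\[
\sum_{\{a,b\}\subseteq A} f(\lambda\cdot d(a,b))\;\geq \sum_{\{a,b\}\subseteq O} f(d(a,b))\qquad\text{for every basis } O\enspace.
\]
For the max-sum and max-min objectives, this is the usual approximation factor.

The max-sum objective is well understood. Local search gives a $2$-approximation under any matroid constraint~\cite{AMT13,BLY12}. Cevallos, Eisenbrand and Zenklusen~\cite{CEZ17} proved that it gives a PTAS for distances of negative type, and combined this with a relevance term. For powers of distances under a cardinality constraint, see~\cite{AG15,CEM18}. These arguments use that a few close pairs hardly affect the objective.

Much less is known when close pairs are expensive. Max-min diversification has a $2$-approximation under a cardinality constraint~\cite{RRT94}. Under a partition matroid with $m$ groups it is called \emph{fair} max-min diversification, and the known polynomial-time factors are $3m-1$~\cite{MMM21}, $m+1$~\cite{AMMM22} and, for $k\leq m$, $O(m/\sqrt{\log m})$~\cite{AT25}. Very recently, Mahabadi, Narayanan and Sivashankar~\cite{MNS26} obtained the factor $6$ in time $2^{O(m2^m)}\mathrm{poly}(n)$, and Ansari et al.~\cite{A+26} obtained the factor $4$ for constant $m$. We are not aware of a constant factor in polynomial time for unbounded $m$.

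A natural approach is to find a fractional basis that puts little mass on each small ball, and to round it. This is done in~\cite{AMMM22,MTW26}, where it gives constant factors if the quotas may be violated. A general $f$ requires more: balls of all radii and all masses matter at once, and even a constant-factor error in the number of close pairs is too much. This leads to two questions.
\begin{enumerate}
\item Can a fractional basis be rounded so that no ball, of any radius, becomes too crowded or too empty?
\item Is there a single algorithm with constant stretch for all metrics, all matroids and all $f$?
\end{enumerate}

\subsection*{Our results}

We answer both questions affirmatively. Let $P$ be the base polytope of $M$, let $B(z,r)=\{u\in X\mid d(z,u)\leq r\}$, and write $x(S)=\sum_{u\in S}x_u$. All input numbers are rational. Functions are given by oracles returning rational values of polynomial size.

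\begin{theorem}\label{thm:round}
There is an absolute constant $C$ and a deterministic polynomial-time algorithm that, given $x\in P$ and $w\in\mathbb{Q}^X$, returns a basis $A$ with $w(A)\geq w^Tx$ and
\begin{equation}\label{eq:balanced}
\big\lfloor x(B(z,r/C))\big\rfloor\;\leq\;|A\cap B(z,r)|\;\leq\;\big\lceil x(B(z,Cr))\big\rceil\qquad\forall z\in X,\ r\geq0\enspace.
\end{equation}
Moreover, $x$ can be written in polynomial time as a convex combination of bases satisfying~\eqref{eq:balanced}.
\end{theorem}

Apart from the floor and the ceiling, there is no error in the number of points, and there is no assumption on the dimension. For comparison, the concentration bounds of swap rounding~\cite{CVZ10} give errors that grow with $n$.

\medskip

Theorem~\ref{thm:round} is precise enough to lose nothing in the number of close pairs. This gives our answer to the second question.

\begin{theorem}\label{thm:stretch}
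There is an absolute constant $K$ and a deterministic polynomial-time algorithm that, for any metric, any matroid and any nondecreasing $f$, returns a basis of stretch $K$.
\end{theorem}

Our proofs give $C=2^{736}$ and $K=200C^5$, so these two theorems are qualitative. We did not try to optimize the constants, and their best values remain open. The constraint cannot be generalized to two matroids: for common bases, no finite stretch is possible unless $\mathrm{P}=\mathrm{NP}$.\footnote{Given an instance of 3-dimensional matching, let $X$ be the set of triples and let two partition matroids take care of the first two coordinates. Two triples have distance $1$ if they share the third coordinate, and $2\lambda$ otherwise. Let $f$ be the indicator function of $[2\lambda,\infty)$. If there is a perfect matching, then any common basis of stretch $\lambda$ is one.}

\medskip

A selection should typically also be relevant, and it should represent the data. We model relevance by scores $w\in\mathbb{Q}^X$. To model representation, we are given a list of \emph{clients} $z\in X$, each with a demand $k_z\in\{1,\dots,k\}$ and a nondecreasing cost function $h_z$. Let $d_j(z,A)$ be the distance from $z$ to its $j$-th closest point of $A$, and for $\lambda\geq1$ let
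\[
\val_\lambda(A)=\sum_{\{a,b\}\subseteq A} f(\lambda\cdot d(a,b))+w(A)-\sum_{z}\sum_{j=1}^{k_z}h_z\big(d_j(z,A)/\lambda\big)\enspace.
\]

\begin{theorem}\label{thm:combined}
One can find in deterministic polynomial time a basis $A$ with $\val_K(A)\geq\val_1(O)$ for every basis $O$.
\end{theorem}

Finally, when the bases are all sets of size $k$, we determine the best stretch.

\begin{theorem}\label{thm:greedy}
Under a cardinality constraint, a greedy algorithm achieves stretch $2$ for every nondecreasing $f$, using $O(nk)$ evaluations of $d$ and $f$. Achieving any stretch below $2$ for all $f$ is NP-hard.
\end{theorem}

For $f(t)=t$, the factor $2$ of the greedy algorithm is due to Birnbaum and Goldman~\cite{BG09}, who used factor-revealing linear programs. The hardness is the classic one for max-min diversification~\cite{RRT94}.

\subsection*{Further related results and implications}

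Theorem~\ref{thm:stretch} gives ordinary approximation factors for homogeneous objectives. Recall that the $p$-mean of positive numbers $t_1,\dots,t_N$ is $(\frac1N\sum_i t_i^p)^{1/p}$, where $p=0$ stands for the geometric mean and $p=-\infty$ for the minimum.

\begin{corollary}\label{cor:means}
Under any matroid constraint, there is a polynomial-time $2K$-approximation for maximizing the $p$-mean of the pairwise distances, for each $p\in[-\infty,\infty)$. The same holds for the $j$-th smallest pairwise distance, where $j$ is part of the input.
\end{corollary}

In particular, fair max-min diversification has a constant-factor approximation for any number of groups. Theorem~\ref{thm:combined} with $f=0$ covers fault-tolerant matroid median with non-uniform demands. Constant factors were known for a cardinality constraint~\cite{HHLLS14} and for uniform demands~\cite{Deng22}.

The lottery in Theorem~\ref{thm:round} is, up to stretch, the most repulsive one with the given marginals, at all scales simultaneously. Let $N_r(A)$ be the number of pairs $\{a,b\}\subseteq A$ with $d(a,b)\leq r$.

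\begin{corollary}\label{cor:lottery}
Let $A$ be drawn from the convex combination in Theorem~\ref{thm:round}, and let $O$ be any random subset of $X$ with marginals $x$. Then $\mathbb{E}[N_r(A)]\leq\mathbb{E}[N_{Kr}(O)]$ for all $r>0$.
\end{corollary}

We build on several earlier ideas. For a single radius and balls of small mass, the upper bound in~\eqref{eq:balanced} is an independent transversal problem, for which existence theorems are due to Haxell~\cite{Hax01} and to Aharoni and Berger~\cite{AB06}. Rounding one binary digit at a time goes back to Lov\'asz, Spencer and Vesztergombi~\cite{LSV86}. Discrepancy under a matroid constraint was studied in~\cite{KLS12,BN16}; see~\cite{BLRT26,BZ26} for recent work. Our potential adapts the key idea of the algorithm of Guo, Fang and Lu~\cite{GFL26} for the Koml\'os problem, which is to bound the norm of a weighted Gram matrix of the rows by steps of negative curvature. See Bansal~\cite{Ban26} for an exposition, and Anand and Chen~\cite{AC26} for a version based on a resolvent. Laminar families of nearly isolated balls were used for fault-tolerant $k$-median by Hajiaghayi et al.~\cite{HHLLS14}.

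The difficulty lies in using the last two ideas together. A matroid and a laminar family can leave a single direction in which to move, whereas discrepancy methods need many. We construct a laminar family in which every ball is covered by two sets of siblings, and we show that constraints on siblings always leave enough directions.

\subsection*{Organization of the paper}

Section~\ref{sec:step} contains the rounding step, which does not involve the metric. In Section~\ref{sec:balls} we apply it to prove Theorem~\ref{thm:round}. Section~\ref{sec:stretch} proves Theorem~\ref{thm:stretch} and the two corollaries, and Section~\ref{sec:combined} adds relevance and coverage. Section~\ref{sec:greedy} treats cardinality constraints and can be read independently.

\section{A local-search based rounding step}\label{sec:step}

Throughout this section, $q$ is a positive integer and $\cL$ is a laminar family of nonempty subsets of $X$ that contains $X$ and all singletons. Thus $|\cL|\leq 2n$, and $\cL$ forms a tree under inclusion. A \emph{row} is a set of siblings in this tree, where $X$ counts as its own only sibling. For a row $R$, let $y(R)=\sum_{S\in R}y(S)$. A member $S\in\cL$ is \emph{fractional} at $y$ if $y(S)\notin\mathbb{Z}$.

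We use the following well-known facts.

\begin{lemma}[see~\cite{Edm70,GLS88,Sch03}]\label{lem:known}
\leavevmode
\begin{enumerate}[label=(\roman*),itemsep=0em]
\item For $y\in qP$, there is a partition of $X$ into \emph{atoms} whose characteristic vectors span the same space as those of the sets $F$ with $y(F)=q\cdot\operatorname{rank}(F)$. The atoms, and the longest feasible step from $y$ in a given direction, can be computed in polynomial time.
\item If a face of $qP$ is intersected with integer lower and upper bounds on $y(S)$ for $S\in\cL$, then all vertices of the resulting polytope are integral. A vertex maximizing a given linear function can be found in polynomial time.
\end{enumerate}
\end{lemma}

Let $N$ be a positive integer. Applying (ii) to $NqP$, we can move any $y\in qP$ within its minimal face so that each $y(S)$, $S\in\cL$, is rounded up or down to a multiple of $1/N$ and $w^Ty$ does not decrease. We call this \emph{snapping} $y$ to the grid $1/N$.

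The goal of this section is to prove the following lemma. Its error bound does not depend on $n$.

\begin{lemma}\label{lem:step}
Let $y^0\in qP$ and $w\in\mathbb{Q}^X$. Let $R_1,R_2,\dots$ be a list of rows with numbers $t_i\geq1$ such that $R_i$ has at most $t_i$ members that are fractional at $y^0$, and
\begin{equation}\label{eq:column}
\sum_{i:\,S\in R_i}t_i^{-2}\leq1\qquad\text{for each $S\in\cL$ that is fractional at $y^0$}\enspace.
\end{equation}
Then one can find in polynomial time an integral $y\in qP$ such that $w^Ty\geq w^Ty^0$, $\lfloor y^0(S)\rfloor\leq y(S)\leq\lceil y^0(S)\rceil$ for all $S\in\cL$, and $|y(R_i)-y^0(R_i)|\leq 20\,t_i^{3/4}$ for all $i$.
\end{lemma}

A row has at most $n$ members, so we can discard all rows with $t_i>n^2$. The algorithm moves a point $y$ in the integral polytope
\[
Q=\{y\in qP\mid \lfloor y^0(S)\rfloor\leq y(S)\leq\lceil y^0(S)\rceil\ \ \forall S\in\cL\}\enspace.
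\]
Let $T(y)$ be the linear space parallel to the minimal face of $Q$ containing $y$. We only move along $T(y)$, so a member of $\cL$ that is not fractional keeps its value forever.

Let $s=2^{14}$. A row is \emph{active} if it currently has at least $s$ fractional members, which implies $t_i\geq s$. Let $J\subseteq\cL$ be the set of all fractional members of active rows. For an active row $R_i$, let $p_i\in\{0,1\}^{\cL}$ be the characteristic vector of its fractional members. With $\xi_S=y(S)-\lfloor y^0(S)\rfloor\in[0,1]$ and $\sigma\in\{-1,1\}$, define
\[
E_{i\sigma}=\sigma\,\frac{y(R_i)-y^0(R_i)}{\sqrt{t_i}}+\frac{128}{t_i}\sum_{S\in R_i}\xi_S(1-\xi_S),\qquad
\omega_{i\sigma}=t_i^{-3}\,e^{E_{i\sigma}-34}\enspace.
\]
Our potential is
\[
\Phi=\one^T(I-W)^{-1}\one,\qquad\text{where}\quad W=\sum_{i\text{ active}}\ \sum_{\sigma}\omega_{i\sigma}\,p_ip_i^T\enspace.
\]
We will maintain the invariant
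\begin{equation}\label{eq:invariant}
\|W\|<1\qquad\text{and}\qquad\Phi\leq5n\enspace,
\end{equation}
where $\|W\|$ is the spectral norm. During a move, the active rows and the vectors $p_i$ are held fixed, which makes $\Phi$ a smooth function of $y$. We write $\Phi''(\delta)$ for its second derivative in direction $\delta$. The parameters $\gamma$, $\epsilon$ and $1/N$ of Algorithm~\ref{alg:local} are inverse polynomials in $n$ and are fixed below.

\medskip
\begin{algorithm}[H]
\While{$y$ is not integral}{
\eIf{some nonzero $\delta\in T(y)$ has $\delta(S)=0$ for all $S\in J$}{
Choose its sign so that $w^T\delta\geq0$, and move along $\delta$ as far as possible in $Q$.
}{
Find $\delta\in T(y)$ with $w^T\delta=0$, $\|\delta\|_2\leq1$ and $\Phi''(\delta)\leq-\gamma/2$.\\
If both points $y\pm\epsilon\delta$ are in $Q$, move to the one with smaller $\Phi$.\\
Otherwise, move as far as possible in $Q$ towards one that is not in $Q$.
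}
Snap $y$ to the grid $1/N$, and update the active rows and the vectors $p_i$.
}
\textbf{return} $y$.
\caption{Local search on the potential $\Phi$, starting with $y=y^0$.}\label{alg:local}
\end{algorithm}
\medskip

The next lemma shows that the second branch has many directions to choose from. This is where we need that rows consist of siblings.

\begin{lemma}\label{lem:dimension}
In the second branch of Algorithm~\ref{alg:local}, we have $|J|\geq s$ and $\dim T(y)\geq(\frac12-\frac1s)|J|$. Moreover, $\|\delta\|_\infty\leq\sum_{S\in J}|\delta(S)|$ for all $\delta\in T(y)$.
\end{lemma}
\begin{proof}
Since $y$ is not integral, it is not a vertex of $Q$, and $T(y)\neq\{0\}$. Hence $J\neq\emptyset$ in the second branch, and so $|J|\geq s$.

The space $T(y)$ consists of all $\delta$ with $\delta(F)=0$ for every atom $F$ and $\delta(S)=0$ for every non-fractional $S\in\cL$. Define a directed graph with one vertex for each atom and one for each non-singleton member of $\cL$. Each fractional $S$ gives an arc, whose tail is the parent of $S$. Its head is $S$ if $|S|>1$, and the atom containing $S$ otherwise. The map $\delta\mapsto(\delta(S))_S$ is an isomorphism from $T(y)$ to the space of circulations of this graph. No arc $S$ is a bridge of the underlying undirected graph. Otherwise $y(S)$ would be constant on the minimal face, which has an integral vertex.

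In the second branch, the arcs outside $J$ form a forest. Each of them thus lies in a cut all of whose other arcs are in $J$, which gives the bound on $\|\delta\|_\infty$. Now contract this forest and delete isolated vertices. This preserves the dimension of the space of circulations, and leaves a bridgeless graph with $|J|$ arcs. The tail of an arc in $J$ is the common parent of an active row, so it is the tail of at least $s$ arcs in $J$. Hence at most $|J|/s$ vertices are tails. Every other vertex is the head of at least two arcs, so there are at most $|J|/2$ of them. The claim follows, because the dimension is at least the number of arcs minus the number of vertices.
\end{proof}

Among that many directions, there is one in which the potential is strictly concave.

\begin{lemma}\label{lem:curvature}
There is $\gamma=\Omega(n^{-16})$, $\gamma\leq1$, with the following property. If~\eqref{eq:invariant} holds in the second branch, then some unit vector $\delta\in T(y)$ satisfies $w^T\delta=0$ and $\Phi''(\delta)\leq-\gamma$.
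\end{lemma}
\begin{proof}
Let $\delta\in T(y)$, and let primes denote derivatives in direction $\delta$. Then
\[
E_{i\sigma}'=\sum_{S\in R_i\cap J}\Big(\frac{\sigma}{\sqrt{t_i}}+\frac{128(1-2\xi_S)}{t_i}\Big)\delta(S),\qquad
E_{i\sigma}''=-\frac{256}{t_i}\sum_{S\in R_i\cap J}\delta(S)^2\enspace.
\]
As $t_i\geq128^2$, the coefficients in $E'_{i\sigma}$ have absolute value at most $2/\sqrt{t_i}$.

Let $G=(I-W)^{-1}=\sum_{j\geq0}W^j$ and $g=G\one\geq\one$. Put $\alpha_{i\sigma}=\omega_{i\sigma}(p_i^Tg)^2$ and $v_{i\sigma}=\sqrt{\alpha_{i\sigma}}\,E'_{i\sigma}$. Let $Z$ be the matrix with columns $\sqrt{\omega_{i\sigma}}\,p_i$, so that $W=ZZ^T$ and $W'g=Zv$. Finally, let
\[
D_S=\sum_{(i,\sigma):\,S\in R_i}\frac{\alpha_{i\sigma}}{t_i}>0\quad(S\in J),\qquad\|\delta\|_D^2=\sum_{S\in J}D_S\,\delta(S)^2\enspace.
\]
Using $\omega''=\omega\cdot((E')^2+E'')$, we obtain
\begin{equation}\label{eq:second}
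\Phi''(\delta)=g^TW''g+2(W'g)^TG(W'g)=\|v\|_2^2-256\|\delta\|_D^2+2\,v^TZ^TGZv\enspace.
\end{equation}
We bound the two positive terms by imposing linear conditions on $\delta$.

First, $\|v\|_2^2$ is a positive semidefinite quadratic form in the variables $\sqrt{D_S}\,\delta(S)$, $S\in J$, with diagonal entries at most $4$. So at most $|J|/10$ of its eigenvalues exceed $40$, and that many conditions ensure $\|v\|_2^2\leq40\|\delta\|_D^2$.

Second, each $p_i$ has at least $s$ ones, all of them in $J$. Hence
\[
\operatorname{tr}W=\sum_{i,\sigma}\omega_{i\sigma}\|p_i\|_1\leq\frac1s\sum_{i,\sigma}\omega_{i\sigma}\|p_i\|_1^2=\frac1s(\chi^J)^TW\chi^J\leq\frac{|J|}{s}\enspace,
\]
and at most $2|J|/s$ eigenvalues of $W$ exceed $\frac12$. The nonzero eigenvalues of $Z^TGZ$ are the numbers $\lambda/(1-\lambda)$, for the nonzero eigenvalues $\lambda$ of $W$. As $v$ is linear in $\delta$, at most $2|J|/s$ conditions ensure $v^TZ^TGZv\leq\|v\|_2^2$.

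We add the condition $w^T\delta=0$. By Lemma~\ref{lem:dimension}, the remaining subspace of $T(y)$ has dimension at least $(\frac25-\frac3s)|J|-1>0$. On this subspace,~\eqref{eq:second} gives $\Phi''(\delta)\leq(120-256)\|\delta\|_D^2\leq-\|\delta\|_D^2$.

It remains to compare the two norms. Each $\omega_{i\sigma}$ is at most a diagonal entry of $W$, and thus less than $1$. Since $\omega_{i,1}\omega_{i,-1}\geq e^{-68}t_i^{-6}$, we get $\alpha_{i\sigma}\geq\omega_{i\sigma}\geq e^{-68}t_i^{-6}$, and so $D_S\geq e^{-68}n^{-14}$. By Lemma~\ref{lem:dimension}, $\|\delta\|_2^2\leq2n^2\sum_{S\in J}\delta(S)^2=O(n^{16})\,\|\delta\|_D^2$.
\end{proof}

We can now complete the analysis of the local search.

\begin{proof}[Proof of Lemma~\ref{lem:step}]
Initially $E_{i\sigma}\leq32$. By~\eqref{eq:column}, the entries in each row of the matrix $W$ then sum to at most $2e^{-2}<\frac12$. Hence $\|W\|<\frac12$ and $\Phi\leq2|\cL|\leq4n$.

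Suppose that~\eqref{eq:invariant} holds at $y$. The matrix $W$ has a nonnegative top eigenvector, so $\Phi\geq1/(1-\|W\|)$, and therefore $\|W\|\leq1-\frac1{5n}$. Each $E_{i\sigma}$ is quadratic in $y$, with derivatives bounded by $\mathrm{poly}(n)$ near $Q$. So the first three derivatives of $W$ in a unit direction lie between $\pm\mathrm{poly}(n)\cdot W$ in the semidefinite order. Consequently there is a polynomial $\Lambda=\Lambda(n)\geq1$ such that, within distance $1/\Lambda$ of $y$, we have $\|W\|\leq1-\frac1{10n}$ and the first three derivatives of $\Phi$ in any unit direction are bounded by $\Lambda$ in absolute value.

Let $\epsilon=\gamma/(4n\Lambda)$, and choose $N=\mathrm{poly}(n)$ so that snapping moves $y$ by at most $\gamma\epsilon^2/(24\Lambda)$. The update at the end of an iteration only lowers entries of $W$, so it increases neither $\|W\|$ nor $\Phi=\sum_j\one^TW^j\one$. There are two kinds of iterations.

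If we choose between $y\pm\epsilon\delta$, then by Taylor's theorem the average potential of these two points is at most $\Phi-\gamma\epsilon^2/4+\Lambda\epsilon^3/6\leq\Phi-\gamma\epsilon^2/6$. We compare them up to an error of $\gamma\epsilon^2/24$. After snapping, $\Phi$ has decreased by at least $\gamma\epsilon^2/12$.

Every other iteration lowers the dimension of the minimal face, so there are at most $n$ of them. The move in the first branch does not change $W$, and a move in the second branch raises $\Phi$ by at most $\Lambda\epsilon$. After snapping, $\Phi$ has increased by at most $1/n$.

Thus~\eqref{eq:invariant} is maintained, and the number of iterations is polynomial. In the second branch, $\delta$ is found by approximating the least eigenvalue of the Hessian of $\Phi$ on a rational subspace, and by Lemma~\ref{lem:curvature} inverse polynomial accuracy suffices. Snapping keeps the encoding length of $y$ polynomial, and $w^Ty$ never decreases.

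Finally, consider a row $R_i$. Up to and including the moment at which it ceases to be active, we have $\omega_{i\sigma}<1$ for both signs. Since $t_i\geq2^{14}$ for such a row, this implies
\[
|y(R_i)-y^0(R_i)|\leq\sqrt{t_i}\,(34+3\ln t_i)\leq8\,t_i^{3/4}\enspace.
\]
While a row is not active, it changes in total by at most $\min\{s,t_i\}\leq s^{1/4}t_i^{3/4}\leq12\,t_i^{3/4}$.
\end{proof}

\section{A rounding procedure that preserves all balls}\label{sec:balls}

In this section we fix $x\in P$, scale the metric so that the smallest positive distance is $1$, and set $\Gamma=256$. A pair $(z,r)$ is \emph{isolated} if $x(B(z,\Gamma r))<2\,x(B(z,r))$. For an isolated pair, we will preserve the mass of a set between the two balls, up to floor and ceiling. For all other pairs, it suffices to preserve masses up to a constant factor, since this loss can be recovered by enlarging the radius.

The following lemma provides the laminar family. We say that a row \emph{lies in} a set if all its members are contained in that set.

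\begin{lemma}\label{lem:laminar}
One can construct in polynomial time a laminar family $\cL$, containing $X$ and all singletons, such that for all $z\in X$ and $r\geq0$:
\begin{enumerate}[label=(\roman*),itemsep=0em]
\item if $(z,r)$ is isolated, then $B(z,r)\subseteq S\subseteq B(z,\Gamma r)$ for some $S\in\cL$, and
\item one can find at most two rows that lie in $B(z,17r)$ and whose members cover $B(z,r)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $r_i=16^{i-1}$ for $i\geq1$. We construct successively coarser partitions $\cP_0,\cP_1,\dots$ of $X$, where $\cP_0$ consists of the singletons and the blocks of $\cP_{i-1}$ have diameter at most $r_i$.

At level $i$, consider the points $c$ with $x(B(c,16r_i))<2\,x(B(c,r_i))$. Among them, choose a maximal set of \emph{centers} whose balls $B(c,r_i)$ are pairwise disjoint. Any two centers are more than $15r_i$ apart. Otherwise, if $c$ is the one with the lighter ball, $B(c,16r_i)$ would contain both balls, contradicting the condition on $c$. For a center $c$, let $S_{c,i}$ be the union of the blocks of $\cP_{i-1}$ that meet $B(c,3r_i)$, and let $\bar S_{c,i}$ be the union of those that meet $B(c,6r_i)$. Then
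\[
B(c,3r_i)\subseteq S_{c,i}\subseteq B(c,4r_i)\subseteq B(c,6r_i)\subseteq\bar S_{c,i}\subseteq B(c,7r_i)\enspace.
\]
So the sets $\bar S_{c,i}$ are disjoint and have diameter at most $14r_i\leq r_{i+1}$. Together with the remaining blocks of $\cP_{i-1}$, they form $\cP_i$.

Let $\cL$ consist of the singletons and all sets $S_{c,i}$. It is laminar, because each $S_{c,i}$ is a union of blocks of $\cP_{i-1}$ inside one block of $\cP_i$, and sets of the same level are disjoint. Once $r_i\geq\diam(X)$, the only set produced is $X$, so polynomially many levels suffice.

For $r<1$ we have $B(z,r)=\{z\}$, and both claims are clear. For $r\geq1$, choose $i$ with $r\leq r_i<16r$. If $(z,r)$ is isolated, then $z$ is among the points considered at level $i$. Some center $c$ thus satisfies $d(z,c)\leq2r_i$, and $B(z,r)\subseteq S_{c,i}\subseteq B(z,6r_i)$. This proves (i).

For (ii), let $B=B(z,r)$. Call a member of $\cL$ \emph{small} if it is contained in a block of $\cP_{i-1}$, and \emph{large} otherwise. Every large member is of the form $S_{c,j}$ with $j\geq i$. We claim that at most one large member \emph{splits} $B$, that is, contains some but not all points of $B$. Indeed, let $S_{c,j}$ be one that does, with $j$ minimal. Then $B\subseteq B(c,4r_j+2r)\subseteq\bar S_{c,j}$. The other sets of level $j$ are disjoint from this block of $\cP_j$, and each set of a higher level either contains it or is disjoint from it. This proves the claim.

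For $u\in B$, let $S(u)$ be the maximal small member containing $u$. Then $S(u)\subseteq B(z,r+r_i)\subseteq B(z,17r)$. If $X$ is small, we use the row $\{X\}$. Otherwise, the parent of $S(u)$ is the minimal large member containing $u$. By the claim, at most two different parents occur, so the sets $S(u)$ form at most two rows.
\end{proof}

Next we define the rows to which Lemma~\ref{lem:step} is applied. Let $\eta\leq1$ be a power of two, and let $m_0=2^{40}\eta$. The \emph{scales} are the numbers $m_0,2m_0,4m_0,\dots$, up to the first one that is at least $k$. For each scale $m$ there are two kinds of rows, and each row $R$ has a \emph{budget} $m_R\geq\max\{m,x(R)\}$.

\medskip\noindent\textbf{Packing rows.}
Two siblings $S,S'$, possibly equal, are \emph{$m$-close} if the set of points within distance $\diam(S\cup S')$ of $S\cup S'$ has $x$-mass at most $m$. This relation is symmetric. For each $S\in\cL$, the packing row $R_m(S)$ consists of the siblings that are $m$-close to $S$, and it has budget $m$. To see that $x(R_m(S))\leq m$, take $S'\in R_m(S)$ maximizing $\diam(S\cup S')$. All points in members of $R_m(S)$ are within this distance of $S$.

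\medskip\noindent\textbf{Covering rows.}
Consider the rows given by Lemma~\ref{lem:laminar}(ii) for all pairs $(z,d(z,u))$ with $z,u\in X$. The diameter of a row is the diameter of the union of its members. Go through those rows with $x(R)\geq m$ in order of nondecreasing diameter, and select a row if it shares no member with a row selected before for this scale. The selected rows are the covering rows of scale $m$, and they have budget $m_R=x(R)$.

\medskip
Given a current point $y$, the packing row $R_m(S)$ is \emph{live} if $y(S)>0$. Covering rows are always live.

\medskip
\begin{algorithm}[H]
Let $\theta$ be the largest power of two with $\theta\leq\eta/n$, and obtain $y$ by snapping $x$ to the grid $\theta$.\\
\While{$\theta<\eta$}{
Apply Lemma~\ref{lem:step} with $q=\frac1{2\theta}$, $y^0=qy$, and the live rows $R$ with $t_R=2m_R/\theta$.\\
Let $y$ be the result divided by $q$, and set $\theta=2\theta$.
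}
\textbf{return} $y$.
\caption{Rounding $x$ to multiples of $\eta$.}\label{alg:digits}
\end{algorithm}
\medskip

\begin{lemma}\label{lem:approx}
Algorithm~\ref{alg:digits} returns a point $y\in P\cap\eta\mathbb{Z}^X$ with $w^Ty\geq w^Tx$ and $\lfloor x(S)\rfloor\leq y(S)\leq\lceil x(S)\rceil$ for all $S\in\cL$. Moreover, for all $z\in X$ and $r\geq0$,
\begin{align}
y(B(z,r))&\leq8\,x(B(z,\Gamma r))+2^{42}\eta\enspace,\label{eq:upper}\\
x(B(z,r))&\leq8\,y(B(z,\Gamma r))+2^{42}\eta\enspace.\label{eq:lower}
\end{align}
\end{lemma}
\begin{proof}
Each step rounds $y(S)$ up or down to a grid containing the integers. This gives the bounds on $y(S)$, and shows that a live row has been live in all earlier iterations. We claim that, throughout the algorithm,
\begin{equation}\label{eq:rows}
|y(R)-x(R)|\leq m_R/2\qquad\text{for every live row }R\enspace.
\end{equation}
After snapping, the left-hand side is at most $\eta\leq2^{-40}m_R$. Assume that~\eqref{eq:rows} holds at the start of an iteration. We check the hypotheses of Lemma~\ref{lem:step}. Positive values of $y$ are at least $\theta$, so a live row $R$ has at most $2m_R/\theta=t_R$ members of positive value. Now let $S\in\cL$ with $y(S)>0$, and fix a scale $m$. If a live packing row $R_m(S')$ contains $S$, then by symmetry $S'$ is a member of positive value of the live row $R_m(S)$. Hence there are at most $2m/\theta$ such rows, and together they contribute at most $\theta/(2m)$ to the sum in~\eqref{eq:column}. At most one covering row of scale $m$ contains $S$, and it also contributes at most $\theta/(2m)$. The sum over all scales is at most $2\theta/m_0\leq1$.

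So Lemma~\ref{lem:step} applies, and it changes $y(R)$ by at most
\[
2\theta\cdot20\,(2m_R/\theta)^{3/4}\leq68\,m_R\,(\theta/m_0)^{1/4}\enspace.
\]
Summed over $\theta=\eta/2,\eta/4,\dots$, this is at most $68\cdot2^{-10}m_R\sum_{j\geq1}2^{-j/4}<0.4\,m_R$. Thus~\eqref{eq:rows} is maintained.

To prove~\eqref{eq:upper}, let $m$ be the least scale with $m\geq x(B(z,51r))$, and let $R$ be one of the rows given by Lemma~\ref{lem:laminar}(ii). It lies in $B(z,17r)$, so any two of its members are $m$-close. If $y(R)>0$, pick $S\in R$ with $y(S)>0$. Then $R$ is a subset of the live row $R_m(S)$, and $y(R)\leq\frac32m$ by~\eqref{eq:rows}. Therefore $y(B(z,r))\leq3m\leq6\,x(B(z,51r))+3m_0$.

To prove~\eqref{eq:lower}, we may assume that $r=d(z,u)$ for some $u$, and that $x(B(z,r))\geq2m_0$. Choose the scale $m$ with $2m\leq x(B(z,r))<4m$. One of the rows given by Lemma~\ref{lem:laminar}(ii) has $x$-mass at least $m$, and its diameter is at most $34r$. It shares a member with a covering row $R$ of scale $m$ and diameter at most $34r$. Then $R$ lies in $B(z,51r)$, and~\eqref{eq:rows} gives $y(R)\geq m/2\geq x(B(z,r))/8$.
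\end{proof}

We say that $y$ is \emph{$c$-balanced} with respect to $x$ if, for all $z\in X$ and $r\geq0$,
\[
y(B(z,r))\leq\lceil x(B(z,cr))\rceil\qquad\text{and}\qquad\lfloor x(B(z,r))\rfloor\leq y(B(z,cr))\enspace.
\]
The next lemma removes the errors in~\eqref{eq:upper} and~\eqref{eq:lower}, provided that very light balls cause no trouble.

\begin{lemma}\label{lem:exact}
Let $y$ be as in Lemma~\ref{lem:approx}, let $\mu\in(0,1]$, and let $b$ be an integer with $2^b\geq8+2^{42}\eta/\mu$. Suppose that $y(B(z,r))\leq\lceil x(B(z,\Gamma r))\rceil$ whenever $x(B(z,\Gamma r))<\mu$. Then $y$ is $\Gamma^{b+1}$-balanced with respect to $x$.
\end{lemma}
\begin{proof}
For the upper bound, we may assume that $m:=x(B(z,\Gamma r))\geq\mu$. If $(z,\Gamma^ir)$ is isolated for some $1\leq i\leq b$, then Lemma~\ref{lem:laminar}(i) gives $S\in\cL$ with $B(z,r)\subseteq S\subseteq B(z,\Gamma^{b+1}r)$, and we conclude by $y(S)\leq\lceil x(S)\rceil$. Otherwise the mass doubles $b$ times, and by~\eqref{eq:upper},
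\[
x(B(z,\Gamma^{b+1}r))\geq2^bm\geq8m+2^{42}\eta\geq y(B(z,r))\enspace.
\]
For the lower bound, we may assume that $m:=x(B(z,r))\geq1$. If $(z,\Gamma^ir)$ is isolated for some $0\leq i<b$, we conclude in the same way by $y(S)\geq\lfloor x(S)\rfloor$. Otherwise $x(B(z,\Gamma^br))\geq2^bm\geq8m+2^{42}\eta$, and~\eqref{eq:lower} gives $y(B(z,\Gamma^{b+1}r))\geq m$.
\end{proof}

To obtain the rounding theorem, we run Algorithm~\ref{alg:digits} twice.

\begin{proof}[Proof of Theorem~\ref{thm:round}]
First round $x$ to $y$ with $\eta=2^{-43}$. The hypothesis of Lemma~\ref{lem:exact} holds for $\mu=\frac1{16}$: if $x(B(z,\Gamma r))=0$, then $y(B(z,r))=0$ because zero coordinates remain zero, and if $0<x(B(z,\Gamma r))<\frac1{16}$, then $y(B(z,r))\leq1$ by~\eqref{eq:upper}. With $b=4$, we find that $y$ is $\Gamma^5$-balanced with respect to $x$.

Now apply the whole construction to $y$ in place of $x$, with $\eta=1$. The result is the characteristic vector $\chi^A$ of a basis. The hypothesis of Lemma~\ref{lem:exact} holds for $\mu=2^{-43}$, because a ball of $y$-mass less than $\mu$ has $y$-mass zero. With $b=86$, we find that $\chi^A$ is $\Gamma^{87}$-balanced with respect to $y$. Combining the two statements gives~\eqref{eq:balanced} with $C=\Gamma^{92}$, and clearly $w(A)\geq w^Tx$.

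The convex combination is obtained by the method of Carr and Vempala~\cite{CV02}. Consider the system in the variables $w$ that has the inequality $w^T(x-\chi^A)\geq1$ for each basis $A$ satisfying~\eqref{eq:balanced}. For every $w$, our algorithm finds a violated inequality. The ellipsoid method~\cite{GLS88} therefore produces an infeasible subsystem of polynomial size. By Farkas' lemma, $x$ is a convex combination of the bases in this subsystem, and the coefficients can be found by linear programming.
\end{proof}

\section{Constant stretch for all monotone objectives}\label{sec:stretch}

From now on we only use the statement of Theorem~\ref{thm:round}. Let $K=200C^5$, and let
\[
\psi(s)=\max_{j\in\mathbb{Z}_{\geq0}}\Big(js-\frac{j(j+1)}2\Big)\qquad(s\geq0)\enspace.
\]
This convex function equals $\binom s2$ at integers, has slope $j$ on $[j,j+1]$, and satisfies $\psi(s)\geq\max\{0,s(s-1)/2\}$.

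Let $\cV$ be a family of sets of diameter at most $Kr$, with repetitions allowed, such that each point is in at most two of them. We call this an \emph{$r$-family}, and we put $\Psi_\cV(y)=\frac12\sum_{V\in\cV}\psi(y(V))$. By counting pairs,
\begin{equation}\label{eq:valid}
\Psi_\cV(\chi^O)\leq N_{Kr}(O)\qquad\forall O\subseteq X\enspace.
\end{equation}
The following lemma shows that the rounded basis matches a convex lower bound of this form. It goes through an affine function, so that all radii can later be combined into a single score vector.

\begin{lemma}\label{lem:pairs}
Given $x\in P$ and $r>0$, one can compute in polynomial time an $r$-family $\cV$ and an affine function $\ell$ such that $\ell(x)\leq\Psi_\cV(x)$, and $N_r(A)\leq\ell(\chi^A)$ for every $A$ satisfying~\eqref{eq:balanced}.
\end{lemma}
\begin{proof}
Let $\mu(u)=x(B(u,Cr))$ and $t(u)=\lfloor\mu(u)\rfloor$. By~\eqref{eq:balanced}, a point $u\in A$ has at most $\lceil\mu(u)\rceil-1\leq t(u)$ other points of $A$ within distance $r$.

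Let $\rho=2C^5r$, and order $X$ by $\mu$, breaking ties in a fixed way. A point $a$ is a \emph{peak} if it is the largest point of $B(a,\rho)$. Peaks are more than $\rho$ apart, so their balls $B(a,C^5r)$ are disjoint. Start with $U_a=B(a,C^5r)$ for each peak $a$. Then, for each remaining point $u$ that has a peak $a$ with $d(u,a)\leq8\rho$ and $\mu(a)\geq\mu(u)$, add $u$ to $U_a$ for one such $a$. The sets $U_a$ are disjoint, $U_a\subseteq B(a,8\rho)$, and $t(u)\leq t(a)$ for all $u\in U_a$. Let $H$ be their union.

\medskip\noindent\textbf{Pairs with a point in $H$.}
Fix a peak $a$, and let $t=t(a)$ and $h=\lceil x(B(a,C^3r))\rceil\geq t$. We choose a ball $Y\subseteq U_a$ and an interval $I$ as follows.
\begin{itemize}[itemsep=0em]
\item If $x(U_a)\geq h$, let $Y=B(a,C^2r)$ and $I=[t,h]$.
\item If $x(U_a)<h$, let $Y=B(a,C^4r)$ and $I=[h-1,h]$. In this case $h-1<x(B(a,C^3r))\leq x(B(a,C^5r))<h$, and in particular $h-1\geq t$.
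\end{itemize}
In both cases $x(Y)\in I$, and $|A\cap Y|\in I$ by~\eqref{eq:balanced}. Let $L$ be an affine function that agrees with $\psi$ at the ends of $I$, so that $L\geq\psi$ on $I$. Define
\[
\ell_a(y)=L(y(Y))+t\cdot y(U_a\setminus Y)\enspace.
\]
All points within distance $r$ of $Y$ belong to $U_a$. So a pair at distance at most $r$ that has a point in $U_a$ is either contained in $Y$ or has a point in $U_a\setminus Y$. Hence $A$ has at most $\ell_a(\chi^A)$ such pairs.

The function $\varphi(s)=\psi(s)-ts$ is nondecreasing for $s\geq t$. In the first case, $L(x(Y))-t\,x(Y)$ is a convex combination of $\varphi(t)$ and $\varphi(h)$. In the second case, it equals $\varphi(x(Y))$. Either way it is at most $\varphi(x(U_a))$, which means that
\begin{equation}\label{eq:peak}
\ell_a(x)\leq\psi(x(U_a))\enspace.
\end{equation}
We now set $\ell(y)=\sum_a\ell_a(y)+\sum_{u\notin H}t(u)\,y_u$. By the above, $N_r(A)\leq\ell(\chi^A)$.

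\medskip\noindent\textbf{Points outside $H$.}
Let $u\notin H$. Put $u_0=u$, and let $u_{i+1}$ be the largest point of $B(u_i,\rho)$. None of $u_0,\dots,u_8$ is a peak, since otherwise $u\in H$. So these points strictly increase, and $d(u_i,u_j)>\rho$ for $i+2\leq j\leq8$, because $u_j$ is larger than $u_{i+1}$. The balls of radius $Cr$ around $u_0,u_2,u_4,u_6,u_8$ are thus disjoint, which gives $x(B(u,9\rho))\geq5\mu(u)$.

Let $B_u\subseteq B(u,25\rho)$ be the union of $B(u,9\rho)$ and all sets $U_a$ meeting it. Go through the sets $B_u$, $u\notin H$, in order of nonincreasing $x$-mass, and select a set if it is disjoint from those selected before. Assign each $u\notin H$ to a selected $B_v$ that meets $B_u$ and has $x(B_v)\geq x(B_u)$. Let $V_v$ consist of $B_v$ and the points assigned to it. Then $V_v\subseteq B(v,50\rho)$ has diameter at most $Kr$. A point outside $H$ is in at most two sets $V_v$. Each $U_a$ is contained in at most one of them and is disjoint from all others. Let $\cV$ consist of the sets $V_v$ and of one or two copies of each $U_a$, such that each $U_a$ is contained in exactly two members of $\cV$. This is an $r$-family.

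Consider $V=V_v$ with $x(V)>0$, and let $\beta=\psi(x(V))/x(V)$. By convexity, $\psi(s)\leq\beta s$ for $0\leq s\leq x(V)$. If $u$ is assigned to $B_v$, then $x(V)\geq5t(u)$, and so $\beta\geq\max\{0,(5t(u)-1)/2\}\geq2t(u)$, as $t(u)$ is an integer. Therefore
\[
\psi(x(V))-\sum_{a:\,U_a\subseteq V}\psi(x(U_a))\;\geq\;\beta\cdot x(V\setminus H)\;\geq\;2\sum_{u\text{ assigned to }B_v}t(u)\,x_u\enspace.
\]
The left-hand side is zero if $x(V)=0$ or if $V$ is a copy of some $U_a$, and no point of positive mass is assigned to such a set. Summing over $\cV$ and dividing by two gives
\[
\Psi_\cV(x)\geq\sum_a\psi(x(U_a))+\sum_{u\notin H}t(u)\,x_u\enspace,
\]
which is at least $\ell(x)$ by~\eqref{eq:peak}.
\end{proof}

Since $\cV$ depends on $x$, we find a suitable fractional basis by the standard round-or-cut method~\cite{CFLP00}.

\begin{lemma}\label{lem:cut}
Let $c$ and $c^*$ be integer-valued functions on the bases, with values of polynomial encoding length. Suppose that for every $x\in P$ one can compute in polynomial time a basis $A_x$ and an affine function $g_x$ such that
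\[
c(A_x)\leq g_x(x)\qquad\text{and}\qquad g_x(\chi^O)\leq c^*(O)\ \text{ for all bases }O\enspace.
\]
Suppose also that the encoding length of $g_x$ has a polynomial bound that does not depend on $x$. Then one can find in polynomial time a basis $A$ with $c(A)\leq\min_Oc^*(O)$.
\end{lemma}
\begin{proof}
For an integer $\tau$, run the ellipsoid method on the polytope $\{y\in P\mid g_x(y)\leq\tau\ \forall x\}$. If a query point $x$ is not in $P$, separate it from $P$. If $x\in P$ and $g_x(x)>\tau$, use the inequality $g_x(y)\leq\tau$. Otherwise stop, having found a basis with $c(A_x)\leq\tau$. If the run ends without a basis, then the polytope is empty, and so $\tau<\min_Oc^*(O)$. Binary search on $\tau$ completes the proof.
\end{proof}

It remains to write the $f$-dispersion in terms of the numbers of close pairs.

\begin{proof}[Proof of Theorem~\ref{thm:stretch}]
Let $r_1<\dots<r_q$ be the positive distances occurring in $X$, and let $\gamma_i=f(Kr_{i+1})-f(Kr_i)\geq0$. After scaling $f$, the $\gamma_i$ are integers. Define
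\[
c(A)=\sum_{i<q}\gamma_iN_{r_i}(A),\qquad c^*(O)=\sum_{i<q}\gamma_iN_{Kr_i}(O),\qquad F=\binom k2f(Kr_q)\enspace.
\]
For bases $A$ and $O$, telescoping gives
\begin{equation}\label{eq:telescope}
\sum_{\{a,b\}\subseteq A}f(K\,d(a,b))=F-c(A)\qquad\text{and}\qquad\sum_{\{a,b\}\subseteq O}f(d(a,b))\leq F-c^*(O)\enspace.
\end{equation}
For the inequality, note that a pair $\{a,b\}$ contributes $f(Kr_i)$ to the right-hand side, where $i$ is the least index with $Kr_i\geq d(a,b)$.

Given $x\in P$, let $\cV_i$ and $\ell_i$ be given by Lemma~\ref{lem:pairs} for $r=r_i$, and let $\ell=\sum_i\gamma_i\ell_i$. Apply Theorem~\ref{thm:round} with the linear part of $-\ell$ as the score vector. This gives a basis $A_x$ with
\[
c(A_x)\leq\ell(\chi^{A_x})\leq\ell(x)\leq\sum_{i<q}\gamma_i\Psi_{\cV_i}(x)\enspace.
\]
Obtain $g_x$ from $\sum_i\gamma_i\Psi_{\cV_i}$ by replacing each term $\psi(y(V))$ with $j\,y(V)-j(j+1)/2$, where $j=\lfloor x(V)\rfloor\leq k$. This does not change the value at $x$, and does not increase the value at any point of $P$. Hence $c(A_x)\leq g_x(x)$, and $g_x(\chi^O)\leq c^*(O)$ by~\eqref{eq:valid}. The coefficients of $g_x$ are combinations of the $\gamma_i$ with polynomially bounded half-integer weights. So Lemma~\ref{lem:cut} applies, and the theorem follows from~\eqref{eq:telescope}.
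\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:means}]
For finite $p$, let $f(t)=\operatorname{sign}(p)\,t^p$ if $p\neq0$, and $f(t)=\log t$ if $p=0$. Apply Theorem~\ref{thm:stretch} to a rational-valued nondecreasing step function $\tilde f$ with $f(t)\leq\tilde f(t)\leq f(2t)$. The result has stretch $2K$ for $f$, so it is a $2K$-approximation for the $p$-mean.

For the $j$-th smallest distance, which includes the case $p=-\infty$, try all distances $\tau$ as the optimal value, and let $f$ be the indicator function of $[\tau,\infty)$. For the correct $\tau$, the returned basis has fewer than $j$ pairs at distance less than $\tau/K$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lottery}]
By Lemma~\ref{lem:pairs}, Jensen's inequality and~\eqref{eq:valid},
\[
\mathbb{E}[N_r(A)]\leq\ell(x)\leq\Psi_\cV(x)\leq\mathbb{E}[\Psi_\cV(\chi^O)]\leq\mathbb{E}[N_{Kr}(O)]\enspace.\qedhere
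\]
\end{proof}

\section{Combinations with relevance and coverage objectives}\label{sec:combined}

The proof of Theorem~\ref{thm:stretch} can accommodate any further term that admits a bound like the one in Lemma~\ref{lem:pairs}. This is immediate for the scores $w$. For coverage costs, we bound the number of points that a client is missing within a given radius. We write $s^+=\max\{s,0\}$.

\begin{lemma}\label{lem:cover}
Given $x\in P$, a client $z$ and $r\geq0$, one can compute an affine function $\ell$ such that $\ell(y)\leq(k_z-y(B(z,r)))^+$ for all $y$, and $(k_z-|A\cap B(z,Kr)|)^+\leq\ell(\chi^A)$ for every $A$ satisfying~\eqref{eq:balanced}.
\end{lemma}
\begin{proof}
If $x(B(z,Cr))\geq k_z$, then $|A\cap B(z,C^2r)|\geq k_z$, and we take $\ell=0$. Otherwise $|A\cap B(z,r)|\leq k_z$, and we take $\ell(y)=k_z-y(B(z,r))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:combined}]
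We keep the notation of the proof of Theorem~\ref{thm:stretch}. Let $r_0=0$, and let $\beta_{z,i}=h_z(r_{i+1})-h_z(r_i)\geq0$ for $0\leq i<q$. After scaling the objective, the numbers $\gamma_i$, $\beta_{z,i}$ and $w_u$ are integers. Define
\begin{align*}
\bar c(A)&=c(A)-w(A)+\sum_{z,i}\beta_{z,i}\,\big(k_z-|A\cap B(z,Kr_i)|\big)^+\enspace,\\
\bar c^*(O)&=c^*(O)-w(O)+\sum_{z,i}\beta_{z,i}\,\big(k_z-|O\cap B(z,r_i)|\big)^+\enspace,
\end{align*}
and let $\bar F=F-\sum_zk_zh_z(0)$. Notice that $(k_z-|A\cap B(z,r)|)^+$ is the number of indices $j\leq k_z$ with $d_j(z,A)>r$. Telescoping as in~\eqref{eq:telescope} therefore gives $\val_K(A)\geq\bar F-\bar c(A)$ and $\val_1(O)\leq\bar F-\bar c^*(O)$.

Given $x\in P$, let $\ell_{z,i}$ be the function from Lemma~\ref{lem:cover} for $z$ and $r_i$. Add the affine function $-w^Ty+\sum_{z,i}\beta_{z,i}\,\ell_{z,i}(y)$ to both $\ell$ and $g_x$, and round $x$ using the new $\ell$. By Lemma~\ref{lem:cover}, the hypotheses of Lemma~\ref{lem:cut} now hold for $\bar c$ and $\bar c^*$, which proves the theorem.
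\end{proof}

\section{The optimal stretch for cardinality constraints}\label{sec:greedy}

In this section, every set of size $k$ is a basis. The greedy algorithm starts with an arbitrary point $a_1$. For $j=2,\dots,k$, it chooses $a_j\notin\{a_1,\dots,a_{j-1}\}$ maximizing $\sum_{i<j}f(2\,d(a_i,a_j))$. Maintaining these sums for all points takes $O(nk)$ evaluations. To analyze the algorithm, we let the greedy points pick their partners in an optimal solution one after the other.

\begin{proof}[Proof of Theorem~\ref{thm:greedy}]
Let $O$ be any set of size $k$. For $j=1,\dots,k$, let $o_j$ be a point of $O\setminus\{o_1,\dots,o_{j-1}\}$ closest to $a_j$. For $i<j$, the point $o_j$ was still available to $a_i$, so
\[
d(o_i,o_j)\leq d(o_i,a_i)+d(a_i,o_j)\leq2\,d(a_i,o_j)\enspace.
\]
In particular $o_j\neq a_i$ for all $i<j$, so $o_j$ was a candidate in step $j$ of the algorithm. Hence
\[
\sum_{i<j}f(2\,d(a_i,a_j))\;\geq\;\sum_{i<j}f(2\,d(a_i,o_j))\;\geq\;\sum_{i<j}f(d(o_i,o_j))\enspace,
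\]
and summing over $j$ shows that the greedy solution has stretch $2$.

For the hardness, take a graph on $X$, and let adjacent vertices have distance $1$ and all other pairs distance $2$. Let $f$ be the indicator function of $[2,\infty)$. If the graph has an independent set of size $k$, then every set of size $k$ with stretch less than $2$ is independent.
\end{proof}

\end{document}
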